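\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=3cm,right=3cm,bottom=4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Sec}{V_e^{e-f}}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Conf}{Conf}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Irreducibility of secant varieties to general algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $l$ be a general linear series of dimension $r$ and index of speciality at least two on a general curve. We prove that the variety of $e$-secant $(e-f-1)$-planes of $l$, with $e-f<r$, is irreducible and reduced whenever its expected dimension is positive. In expected dimension zero it is non-empty and reduced, and monodromy permutes its points transitively. This extends to secant planes the irreducibility theorems of Fulton--Lazarsfeld and Eisenbud--Harris. The proof uses a family of cuspidal curves with linear series, parametrised by a Grassmannian, in which secant divisors become solutions of a Schubert problem.
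\end{abstract}

\section{Introduction}

Linear spaces meeting a projective curve in unexpectedly many points control much of its extrinsic geometry. They are also the subject of some of the oldest enumerative formulas, from Cayley's count of quadrisecant lines to the general formula of Macdonald \cite[Chapter VIII, \S4]{ACGH}. These formulas compute a cohomology class. They do not say whether the locus carrying the class is reduced, nor into how many families it breaks up.

The trisecant lines of a space curve already illustrate the question. For a general canonical curve of genus $4$ they are the two rulings of the quadric containing the curve, so they form a disconnected family although the curve has general moduli. We show that this cannot happen once the index of speciality is at least two, whatever the ambient dimension and the type of secant plane.

\bigskip

We work over $\C$. Let $C$ be a smooth curve of genus $g$ with a linear series $l$ of type $g^r_d$. For integers $0<f<e$, the \emph{secant variety}
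\[ \Sec(l)=\{D\in C_e \mid \dim(l-D)\geq r-e+f\} \]
parametrises the divisors of degree $e$ imposing at most $e-f$ conditions on $l$. Throughout we write
\[ s=g-d+r,\quad \rho=g-(r+1)s,\quad k=e-f,\quad a=r+1-k,\quad \delta=e-af. \]
Thus $s$ is the index of speciality, $\rho$ is the Brill--Noether number, and $\delta$ is the expected dimension of $\Sec(l)$. The case $a=1$ is that of the incidence varieties, which belong to the classical theory of uniform position, and we assume $a\geq2$.

For the varieties $G^r_d(C)$ of a general curve, the existence and dimension theorems are completed by an irreducibility theorem. If $\rho>0$, then $G^r_d(C)$ is irreducible by Fulton--Lazarsfeld \cite{FL} and Gieseker \cite{Gi}. If $\rho=0$, monodromy permutes its points transitively by Eisenbud--Harris \cite{EH3}.

For secant varieties the dimension theorem is due to Farkas \cite{Fa}. Partial existence results were obtained in \cite{ACGH,CM,Fa}, and enumerative questions were studied in \cite{Co,CHZ}. Ungureanu \cite{Un} examined intersections of secant varieties and the validity of the formulas that count them. Recently Cela and Lian \cite{CL} determined exactly when a general curve carries \emph{some} series with a secant plane of given type. They construct one generically smooth component of the space of pairs $(l,D)$, which leaves open whether there are other, possibly non-reduced, components. Our main result supplies the irreducibility theorem for the secant varieties of a general series.

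\begin{thm}\label{thm:main}
Let $C$ be a general curve of genus $g$ and let $l$ be a general $g^r_d$ on $C$, where $\rho\geq0$ and $g-d+r\geq2$. Let $0<f<e$ satisfy $e-f<r$, and put $\delta=e-f(r+1-e+f)$.
\begin{enumerate}
\item[(i)] The scheme $\Sec(l)$ is non-empty if and only if $\delta\geq0$. It is then reduced of pure dimension $\delta$.
\item[(ii)] If $\delta>0$, then $\Sec(l)$ is irreducible, and so is its inverse image in $C^e$.
\item[(iii)] If $\delta=0$, then the monodromy over the space of pairs $(C,l)$ acts transitively on $\Sec(l)$.
\end{enumerate}
\end{thm}

For example, the trisecant lines of a general Brill--Noether space curve with $d\leq g+1$ form an irreducible family. The hypothesis $s\geq2$ is sharp: (ii) fails for the trisecants of a canonical curve of genus $4$, and (i) fails for those of a canonical curve of genus $5$. When $s=2$ the residual series is a pencil, and the statement is related to the irreducibility of splitting loci proved by Larson, Larson and Vogt \cite{LLV}, which we do not use. We do not prove that $\Sec(l)$ is smooth away from the next secant locus; the corresponding Gieseker--Petri question is raised in \cite{CL}.

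The theorem yields a uniform position principle for secant planes, and an existence statement for curves and series that need not be general.

\begin{cor}\label{cor}
Keep the numerical hypotheses of Theorem \ref{thm:main}.
\begin{enumerate}
\item[(i)] If $\delta>0$ and $C$ and $l$ are general, then a general $D\in\Sec(l)$ consists of $e$ distinct points, any $e-f$ of which impose independent conditions on $l$.
\item[(ii)] If $\delta\geq0$, then $\Sec(l)\neq\emptyset$ for every $g^r_d$ on every smooth curve of genus $g$.
\end{enumerate}
\end{cor}

\bigskip

The method of \cite{FL} does not apply directly, because secant bundles are not ample in general. Instead we degenerate to the cuspidal rational curves of \cite{EH1}, which we produce as follows. Let $W$ be an $s$-dimensional subspace of a suitable space $H$ of polynomials. The Wronskians $\Wr(W,v)$, for $v\in H$, form a $g^r_d$ on $\p^1$ with $g$ cusps. Secant divisors of this series correspond to spaces $M$, with $W\subset M\subset H$, that satisfy Schubert conditions \emph{not involving $W$}. The secant variety is therefore a general fibre of a map from a Grassmann bundle to the Grassmannian of all $W$. A similar parametrisation by a Grassmannian occurs in Lazarsfeld's work on K3 surfaces \cite{La1}. We prove that the Grassmann bundle is irreducible and that the map is smooth along a line. These two facts force the general fibre to be irreducible.

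Section \ref{sec:prelim} introduces the Schubert problem, and Section \ref{sec:inf} proves that its space of solutions is irreducible. The line is constructed in Section \ref{sec:lines}. In Section \ref{sec:deg} we compare the Schubert problem with secant varieties of cuspidal curves, and in Section \ref{sec:proof} we prove Theorem \ref{thm:main}.

\section{Preliminaries on secant varieties and Wronskians}\label{sec:prelim}

Let $l=(L,U)$ be a $g^r_d$ on an integral curve. We define $\Sec(l)$ as the subscheme of the Hilbert scheme of $e$ points where the evaluation map $U\otimes\mathcal O\to L^{[e]}$ has rank at most $k$. In families this gives a scheme proper over the base. Near a divisor supported at smooth points, every component has relative dimension at least $\delta$. Over a smooth base the scheme is Cohen--Macaulay where equality holds.

Let $P_i$ be the space of polynomials in $z$ of degree less than $i$. The Wronskian $\Wr(M)$ of a finite-dimensional space $M$ of polynomials is defined up to a scalar. Its order of vanishing at $p\in\C$ is the ramification weight $\wt_p(M)$. If $w_1,\dots,w_s$ is a basis of $W$, we write $\Wr(W,v)=\Wr(w_1,\dots,w_s,v)$. We shall use the classical identity
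\begin{equation}\label{eq:wr}
\Wr\bigl(\Wr(W,v_1),\dots,\Wr(W,v_j)\bigr)=\Wr(W)^{j-1}\Wr(W,v_1,\dots,v_j).
\end{equation}

Put
\[ m=a+s,\qquad N=r+1+s=m+k,\qquad P=P_{N+\rho}. \]
For $0<j<N$, consider the Schubert variety
\[ \Omega_j=\{M\in G(j,P)\mid \dim(M\cap P_{N-1})\geq j-1\}. \]
It is Cohen--Macaulay, smooth outside $G(j,P_{N-1})$, and of dimension $n_j=j(N-j)+\rho$. Note that
\[ n_s=g,\qquad n_{s+1}=d,\qquad n:=n_m=mk+\rho=g+ak-as. \]
For $M\in\Omega_j$ we have $\deg\Wr(M)\leq n_j$, and we set $\wt_\infty(M)=n_j-\deg\Wr(M)$. The coefficients of $\Wr(M)$ are linear forms in the Pl\"ucker coordinates without common zeros. Hence $\Wr:\Omega_j\to\p^{n_j}$ is finite and surjective. As in \cite{EH1}, it follows that for distinct points $q_i\in\p^1$ and integers $\omega_i\geq0$,
\begin{equation}\label{eq:plucker}
\dim\{M\in\Omega_m\mid \wt_{q_i}(M)\geq\omega_i\text{ for all }i\}\leq n-\textstyle\sum_i\omega_i.
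\end{equation}

For $p\in\C$, let $\Sigma(p)\subset G(m,P)$ be the locus where the jet map
\[ M\to\C^{s+1},\qquad v\mapsto\bigl(v(p),v'(p),\dots,v^{(s)}(p)\bigr) \]
has rank at most $s$. It is a special Schubert variety of codimension $a$ and class $\sigma_{1^a}$. Let $\Sigma^\circ(p)$ be the open subset where the rank equals $s$. We have $\wt_p\geq a$ on $\Sigma(p)$, with equality exactly for the vanishing sequence $(0,\dots,s-1,s+1,\dots,m)$. On $\Sigma(p)\setminus\Sigma^\circ(p)$ we have $\wt_p\geq2a+2$.

Let $\Conf_e\subset\C^e$ be the set of tuples $p=(p_1,\dots,p_e)$ of distinct points. Our Schubert problem is
\begin{align*}
X&=\{(M,p)\in\Omega_m\times\Conf_e\mid M\not\subset P_{N-1},\ M\in\Sigma(p_j)\text{ for all }j\},\\
Y&=\{(W,M,p)\mid (M,p)\in X,\ W\in G(s,M)\}.
\end{align*}
The $N$-dimensional spaces $H$ with $P_{N-1}\subset H\subset P$ form a $\p^\rho$. Taking $H=M+P_{N-1}$ maps $X$ and $Y$ to $\p^\rho$, with fibres $X_H$ and $Y_H$. We write $Y_W$ for the fibre of $Y_H\to G(s,H)$ over $W$. A general $W$ in a general $H$ is a general point of $\Omega_s$, and then $H=W+P_{N-1}$.

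Sections \ref{sec:inf} and \ref{sec:lines} concern only $X$ and $Y$, and there we also allow $f=0$.

\section{Infinitesimal study of the Schubert conditions}\label{sec:inf}

Let $M\in\Sigma^\circ(p)$. The kernel $K_p\subset M$ of the jet map has dimension $a$. Up to a scalar, there is a unique non-zero combination $u_p$ of derivatives of order at most $s$ at $p$ that vanishes on $M$. The normal space to a determinantal locus is the space of maps from the kernel to the cokernel. Therefore, near $(M,p)$, the condition $M\in\Sigma(p)$ is given by $a$ equations with differentials
\begin{equation}\label{eq:diff}
(\xi,\dot p)\mapsto u_p(\xi\phi)+\dot p\,u_p(\phi'),\qquad \phi\in K_p,
\end{equation}
where $\xi\in\Hom(M,P/M)$. In particular, the conormal space of $\Sigma(p)$ at $M$ consists of the operators $\phi\otimes u_p:v\mapsto u_p(v)\phi$ with $\phi\in K_p$. We abbreviate $u_{p_j}$ to $u_j$.

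We call $(W,M,p)\in Y_H$ \emph{regular} if $M\in\Sigma^\circ(p_j)$ for all $j$ and the $ae$ differentials \eqref{eq:diff} are independent on
\[ \Hom(M/W,H/M)\oplus\C^e. \]
This space has dimension $ak+e=ae+\delta$. Hence at a regular point $Y_H\to G(s,H)$ is smooth of relative dimension $\delta$. Moreover $X\to\p^\rho$ is then smooth at $(M,p)$.

\begin{lem}\label{lem:reg}
Suppose that $\wt_{p_j}(M)=a$ for all $j$. Let $\Phi_j\subset M$ be the $(a-1)$-dimensional space of polynomials vanishing to order at least $s+2$ at $p_j$. Then $(W,M,p)$ is regular if and only if the map
\[ \nu_W:\bigoplus_j\Phi_j\to (M/W)\otimes(H/M)^\vee,\qquad (\phi_j)\mapsto\sum_j\bar\phi_j\otimes u_j \]
is injective.
\end{lem}

\begin{proof}
The derivatives of order less than $s$ are independent on $M$, so $u_j$ has order exactly $s$. For $\phi\in K_{p_j}$, the number $u_j(\phi')$ is therefore a fixed non-zero multiple of $\phi^{(s+1)}(p_j)$. A linear relation among the differentials \eqref{eq:diff} is thus an element of $\ker\nu_W$.
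\end{proof}

The next lemma is a Gieseker--Petri theorem for the varieties $\Sigma(p_j)$. Its proof is modelled on \cite{EH2}; for generic transversality see \cite{So}. The lemma holds for any $1\leq s<m$ and in any ambient space $P_i$.

\begin{lem}\label{lem:petri}
Let $p_1,\dots,p_e$ be general and let $M\in\bigcap_j\Sigma^\circ(p_j)$. If $\phi_j\in K_{p_j}$ are not all zero, then the operator $T=\sum_j\phi_j\otimes u_j$ sends some monomial to a polynomial of larger degree.
\end{lem}

\begin{proof}
The set of $p$ for which the statement fails is constructible. So we may work over the field of Puiseux series, with $p_1,\dots,p_e$ algebraically independent over $\C$ and $0<|p_1|<\dots<|p_e|$.

Say that the matrix entry of an operator taking $z^i$ to $z^{i+w}$ has \emph{weight} $w$. Let $\|T\|_j$ be the largest absolute value of an entry of $T$ in the basis $(z/p_j)^i$. Passing from $j-1$ to $j$ multiplies the entries of weight $w$ by $(p_j/p_{j-1})^w$. Hence, if $\|T\|_{j-1}>0$ is attained in some positive weight, then $\|T\|_j$ is attained only in positive weights.

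Put $R_j=\phi_j\otimes u_j$ and $T_j=R_1+\dots+R_j$. Every $u_i$ vanishes on $M$, so $T_j^2=0$. We prove by induction that if $\phi_1,\dots,\phi_j$ are not all zero, then $T_j\neq0$ and $\|T_j\|_j$ is attained in some positive weight. The case $j=e$ gives the lemma.

Rescale so that $\max(\|T_{j-1}\|_j,\|R_j\|_j)=1$, and reduce the matrices in the basis $(z/p_j)^i$ to the residue field. We obtain $\bar T_j=\bar T_{j-1}+\bar R_j$. The two summands are not both zero, and by induction $\bar T_{j-1}$ has entries only in positive weights.

Suppose that $\bar T_j$ has no entry of positive weight. It is then triangular and nilpotent, so its diagonal vanishes. Hence the diagonal of $\bar R_j$ vanishes too. Now $\bar R_j=\phi\otimes u$, where $(z-1)^{s+1}$ divides $\phi$ and $u(z^i)=\chi(i)$ for a polynomial $\chi$ of degree at most $s$. If $\bar R_j\neq0$, then $\phi$ has at least $s+2$ non-zero coefficients while $\chi$ has at most $s$ zeros, so some diagonal entry is non-zero. Therefore $\bar R_j=0$, and $\bar T_j=\bar T_{j-1}$ is non-zero of positive weight. This is a contradiction.
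\end{proof}

\begin{prop}\label{prop:X}
Let $\delta\geq0$. Every component of $X$ is generically reduced of dimension $n+e-ae$. Moreover, $X$ is irreducible unless $a=s=2$ and $\delta=\rho=0$. If $\delta>0$, then $X_H$ is irreducible for general $H$.
\end{prop}

\begin{proof}
For $p\in\Conf_e$ put $Z_j=\Omega_m\cap\Sigma(p_1)\cap\dots\cap\Sigma(p_j)$. By \eqref{eq:plucker}, it has the expected dimension $n-aj$, so it is Cohen--Macaulay. Every component of $X$ has dimension at least $n+e-ae$. It therefore has exactly this dimension and dominates $\Conf_e$. From now on let $p$ be general.

\emph{The $Z_j$ are normal.} By \eqref{eq:plucker}, the loci in $Z_j$ where $M\subset P_{N-1}$, or where $M\notin\Sigma^\circ(p_i)$ for some $i$, have codimension at least two. At any other point $\Omega_m$ is smooth. It is invariant under the automorphisms of $P$ that preserve degrees, so its conormal space consists of operators that strictly lower degrees. By Lemma \ref{lem:petri} the intersection defining $Z_j$ is transverse there. Serre's criterion shows that $Z_j$ is normal, and the first assertion follows.

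\emph{The $Z_j$ are irreducible.} Since $k=\delta+(a-1)f$, we have
\begin{equation}\label{eq:slack}
mk-ae=(s-2)k+2\delta+(a-2)f.
\end{equation}
Outside the excluded case this gives $ae<mk+\min(\rho,1)$. We first show that
\begin{equation}\label{eq:pieri}
[\Omega_m]\cdot\sigma_{1^a}^{\,j-1}\cdot\sigma_{1^{a+1}}\neq0\qquad(1\leq j\leq e).
\end{equation}
Index the Schubert subvarieties of $\Omega_m$ by the partitions contained in $(k+\rho,k^{m-1})$, so that dimension equals size. By Pieri's formula, multiplication by $\sigma_{1^c}$ removes $c$ boxes from distinct rows in all possible ways. List the boxes column by column. Every initial segment of the list is a partition. Among the first $mk+\min(\rho,1)$ boxes, any $a+1\leq m$ consecutive ones lie in distinct rows. Hence the product of \eqref{eq:pieri} with $\sigma_1^{\,n-aj-1}$ is positive.

Assume that $Z_{j-1}$ is irreducible, and consider the projective bundle
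\[ Q=\{(M,[u])\mid M\in Z_{j-1},\ u|_M=0\}\longrightarrow\p(P^\vee). \]
By \eqref{eq:pieri}, the image of $Q$ meets every linear space $\p^{s-1}$. Its dimension therefore exceeds the codimension of a $\p^s$. By the connectedness theorem \cite[Theorem 3.3.3]{La2}, the inverse image in $Q$ of every $\p^s$ is connected. Apply this to the $\p^s$ of derivatives of order at most $s$ at $p_j$. We find that $Z_j$ is connected, hence irreducible. Thus $X$ is irreducible.

Finally let $\delta>0$, so that $ae<mk$. The case $\rho=0$ shows that $G(m,H)\cap\bigcap_j\Sigma(p_j)$ is integral of the expected dimension for $H=P_N$. These intersections form a proper family over $\p^\rho$, which is Cohen--Macaulay and flat near $P_N$. So the general one is integral too. Thus $X\to\p^\rho\times\Conf_e$ is dominant with irreducible general fibre. It follows that $\C(\p^\rho)$ is algebraically closed in $\C(X)$, which is the last assertion.
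\end{proof}

\section{Lines of regular points}\label{sec:lines}

This section is devoted to the following statement.

\begin{prop}\label{prop:line}
Let $H$ be general. If $\delta\geq0$, then $Y_H$ has a regular point. If $\delta>0$, then there exist $(M,p)\in X_H$ and a line in $G(s,M)$ all of whose points are regular.
\end{prop}

Both conclusions are open conditions on $(M,p)$, and they imply that $X\to\p^\rho$ is smooth there. So it suffices to treat $H=P_N$. Next, replace $W$, $M$ and $P_N$ by their inverse images under differentiation. This raises $s$ by one and preserves $a,k,f$. It also preserves the equations of $Y_W$ and takes lines to lines. We may therefore assume in this section that
\[ \rho=0,\qquad s=2,\qquad m=a+2. \]
We view $P_N$ as $H^0(\p^1,\mathcal O(N-1))$ and use changes of coordinate on $\p^1$ freely.

Fix $a$. A \emph{configuration of type $(\delta,f)$} consists of $e=\delta+af$ distinct points $p_j\in\p^1$ and a space $M\in\bigcap_j\Sigma^\circ(p_j)\subset G(m,P_{m+k})$, where $k=\delta+(a-1)f$. The only configuration of type $(0,0)$ is $M=P_m$. We say that a configuration is
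\begin{itemize}
\item \emph{good} if some $W\in G(2,M)$ is regular;
\item \emph{very good} if the non-regular $W$ have codimension at least two in $G(2,M)$;
\item a \emph{block} if $p_j\neq0,\infty$ for all $j$, if $M$ is unramified at $\infty$, and if $W_\infty=M\cap P_{k+2}$ is regular.
\end{itemize}
A configuration is very good exactly when $G(2,M)$ contains a line of regular points. A type is called good, or very good, if some configuration of that type is. For $\delta>0$ the configurations of a given type form an irreducible variety by Proposition \ref{prop:X}, so the general one then has the same property.

\subsection{Explicit configurations}

\begin{lem}\label{lem:base}
There are blocks of types $(1,0)$ and $(0,1)$. The types $(1,0)$ and $(1,1)$ are very good.
\end{lem}

\begin{proof}
For type $(1,0)$, let $M$ be spanned by the $(z-1)^i$ with $0\leq i\leq m$ and $i\neq2$, and let $p_1=1$. By Lemma \ref{lem:reg}, $W$ fails to be regular exactly when $W\cap\Phi_1\neq0$. This happens in codimension two. At a general point of $\p^1$, non-zero elements of $\Phi_1$ vanish to order at most $a-2$. If we move that point to $\infty$, then the elements of $W_\infty$ vanish there to order at least $a$, so we obtain a block.

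For the other two types let $e\in\{a,a+1\}$, so that $f=1$, $k=e-1$ and $N=a+e+1$. The $p_j$ will be the $e$-th roots of unity $\zeta$. Put
\[ \chi(i)=(i-e+1)(i-2e+1),\qquad u_\zeta(z^i)=\chi(i)\zeta^i. \]
Then $u_\zeta$ is a combination of derivatives of order at most two at $\zeta$. Let $M$ be spanned by
\[ v_*=z^{e-1}\qquad\text{and}\qquad v_i=\frac1e\Bigl(z^i+\frac{2e-1-i}{i+1}\,z^{i+e}\Bigr),\quad 0\leq i\leq a. \]
Every $u_\zeta$ vanishes on $M$. The degrees occurring in $M$ are $e-1,\dots,e+a$, so $M$ is unramified at $\infty$ and $W_\infty=\langle v_*,v_0\rangle$. The orders at $0$ are $0,\dots,a,2e-1$, which gives weight $2e-a-2$. The total weight is $mk=ae+2e-a-2$, so the weight at each $\zeta$ is exactly $a$. Among $0\leq i<N$, the function $\chi$ vanishes precisely on the residue class $-1$ modulo $e$. Hence, up to a scalar, the only relation among the $u_\zeta$ is $\sum\zeta u_\zeta=0$.

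Define $J:P_N\to\C^3$ by $J(z^i)=\bigl(1,\ i-e+1,\ (i-e+1)\chi(i)\bigr)$. These three polynomials in $i$, together with $\chi$, span all cubics. Therefore $\Phi_\zeta$ is the kernel on $M$ of $v\mapsto J(v(\zeta z))$. We have $v_i(\zeta z)=\zeta^iv_i(z)$ and
\[ J(v_*)=(1,0,0),\qquad J(v_i)=(\ast,1,-\chi(i)). \]
The numbers $\chi(0),\dots,\chi(a)$ are distinct, since $\chi$ decreases up to $(3e-2)/2\geq a$.

Consider the line of subspaces $W=\langle v_*,\,t_0v_0+t_1v_1\rangle$, and assume that $t_1=0$ if $e=a$. As $\chi(0)\neq\chi(1)$, we have $W\cap\Phi_\zeta=0$ for all $\zeta$. If $\nu_W$ is not injective, there is consequently an element $v=\sum c_iv_i\notin W$ that lies in $W+\Phi_\zeta$ for every $\zeta$. Taking a determinant, we find that
\[ F(\zeta)=\sum_{i=0}^a c_i\zeta^i\bigl[t_0(\chi(0)-\chi(i))+t_1\zeta(\chi(1)-\chi(i))\bigr] \]
vanishes at all $e$-th roots of unity. It also vanishes at $0$ and has degree at most $e$, so $F=0$. Setting $c_{a+1}=0$, we obtain
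\[ t_0c_j(\chi(0)-\chi(j))+t_1c_{j-1}(\chi(1)-\chi(j-1))=0\qquad(1\leq j\leq a+1). \]
If $t_1=0$, then $c_1=\dots=c_a=0$. If $t_1\neq0$, the equations for $j=a+1,\dots,3$ give $c_a=\dots=c_2=0$, and the equation for $j=1$ gives $t_0c_1=t_1c_0$. In both cases $v\in W$, a contradiction. Thus $e=a$ gives a block and $e=a+1$ gives a very good configuration.
\end{proof}

\subsection{Gluing}

The charts in the next proof are a local form of the theory of limit linear series; compare \cite{Sp}.

\begin{lem}\label{lem:glue}
Let $\tau$ be a good type and let $\beta$ be the type of a block.
\begin{enumerate}
\item[(i)] The type $\tau+\beta$ is good.
\item[(ii)] If $\tau+\beta$ is very good and has $\delta>0$, then $\tau+2\beta$ is very good.
\end{enumerate}
\end{lem}

\begin{proof}
Take a good configuration $(M_0,p)$ of type $\tau$, with $M_0\subset P_{N_0}$. Take also a block $(M_1,q)$ of type $\beta$, with $M_1\subset P_{m+k_1}$. If $M_0$ is unramified at $y$, the spaces $W_0\in G(2,M_0)$ ramified at $y$ form an irreducible hyperplane section $\Theta_y$. A given $W_0$ lies on only finitely many $\Theta_y$. So we may choose the coordinate such that $M_0$ is unramified at $0$ and $\infty$, and $\Theta_0\neq\Theta_\infty$.

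\smallskip
\emph{Step 1: the family.} The $m$-dimensional subspaces of $P_{m+k_1}$ unramified at $\infty$ are the spaces
\[ M_1(x)=\Bigl\langle z^{k_1+i}+\sum_{j<k_1}x_{ij}z^j\ \Big|\ 0\leq i<m\Bigr\rangle. \]
For $\epsilon\in\C$ and a polynomial $v=\sum v_iz^i$, put
\[ \gamma(v)=z^{k_1}v+\sum_{i<m}\sum_{j<k_1}v_i\,x_{ij}\,\epsilon^{k_1+i-j}z^j. \]
Let $M_0$ now vary among spaces unramified at $0$. For fixed $\epsilon\neq0$, the map $(x,M_0)\mapsto\gamma(M_0)$ is an open embedding into $G(m,P_{N_0+k_1})$. For $\epsilon=0$ we have $\gamma(M_0)=z^{k_1}M_0$. On the other hand, the space obtained from $\gamma(M_0)$ by the substitution $z\mapsto\epsilon z$ extends regularly to $\epsilon=0$, with value $M_1(x)$. To see this, use the basis $z^i+O(z^m)$ of $M_0$.

Conjugating by $z\mapsto1/z$ gives a second operator $\gamma'$, depending on parameters $(x',\epsilon')$. It adds to $v\in P_{N_0}$ terms of degree at least $N_0$, determined by the top $m$ coefficients of $v$. The operators $\gamma$ and $\gamma'$ commute.

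Let $B$ be the scheme of tuples $b=(M_0,p,x,q,\epsilon,x',q',\epsilon')$ for which $M=\gamma\gamma'(M_0)$ satisfies the three groups of conditions
\[ M\in\Sigma(p_j),\qquad M\in\Sigma(\epsilon q_j),\qquad M\in\Sigma\bigl(1/(\epsilon'q'_j)\bigr). \]
The second and third groups are written in the rescaled coordinates, so that they make sense when $\epsilon$ or $\epsilon'$ vanishes. At $\epsilon=\epsilon'=0$ the three groups involve only $(M_0,p)$, $(x,q)$ and $(x',q')$ respectively. They are the equations for configurations of types $\tau$, $\beta$ and $\beta$.

Let $b_0\in B$ be the point given by our good configuration and two copies of our block. The equations have independent differentials there, so $(\epsilon,\epsilon'):B\to\C^2$ is smooth at $b_0$. We replace $B$ by a small irreducible neighbourhood of $b_0$. Its points with $\epsilon\epsilon'\neq0$ give configurations of type $\tau+2\beta$.

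\smallskip
\emph{Step 2: regularity near the boundary.} Let $\mathbf G\to B$ be the bundle with fibres $G(2,M_0)$. Let $\mathcal N\subset\mathbf G$ be the closure of the set of $(b,W_0)$ such that $\epsilon\epsilon'\neq0$ and $W=\gamma\gamma'(W_0)$ is not regular. We claim:
\begin{itemize}
\item[(a)] $(b_0,W_0)\notin\mathcal N$ if $W_0\notin\Theta_0\cup\Theta_\infty$ and $W_0$ is regular for $M_0$;
\item[(b)] when $\epsilon=0\neq\epsilon'$, we have $(b,W_0)\notin\mathcal N$ if $W_0\notin\Theta_0$ and $\gamma'(W_0)$ is regular for $\gamma'(M_0)$.
\end{itemize}
For (a), we describe variations that leave $W$ fixed. We may vary $p,q,q'$ freely, and we may vary $M_0$ among spaces containing $W_0$. We may also vary $x$ subject to
\[ \sum_{i<m}v_i\,\epsilon^i\,\dot x_{ij}=0\qquad\text{for all }v\in W_0\text{ and all }j, \]
and $x'$ similarly. As $W_0$ is unramified at $0$, these conditions extend regularly to $\epsilon=0$, where they become $\dot x_{0j}=\dot x_{1j}=0$. They then describe the variations of $M_1(x)$ that contain $W_\infty$.

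At $(b_0,W_0)$, the Jacobian of the equations along all these directions is block diagonal. Its three diagonal blocks are surjective, by the regularity of $W_0$ and of the two copies of $W_\infty$. So it is surjective nearby, which proves (a). The proof of (b) is the same, with $\gamma'(M_0)$ in place of $M_0$ and with only the operator $\gamma$. Running the proof of (a) with only $\gamma$ gives (i).

\smallskip
\emph{Step 3: proof of (ii).} Suppose that $\tau+2\beta$ is not very good. By (a) we have $\mathcal N\neq\mathbf G$, so $\mathcal N$ has a divisorial component $\mathcal R$ dominating $B$. Again by (a), $\mathcal R$ does not contain the fibre over $b_0$. As $\mathbf G$ is smooth, near $b_0$ it is therefore a flat family of divisors $\mathcal R_b\subset G(2,M_0)$ of some degree $\kappa>0$.

As $b$ runs through $\{\epsilon=0,\ \epsilon'\neq0\}$, the spaces $\gamma'(M_0)$ sweep out an open set of configurations of type $\tau+\beta$. The general one is very good by hypothesis. For general such $b$, claim (b) shows that $\mathcal R_b$ is supported on $\Theta_0$, so $\mathcal R_b=\kappa\Theta_0$. Specialising to $b_0$ gives $\mathcal R_{b_0}=\kappa\Theta_0$. Exchanging $\epsilon$ and $\epsilon'$ gives $\mathcal R_{b_0}=\kappa\Theta_\infty$. This contradicts $\Theta_0\neq\Theta_\infty$.
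\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:line}]
The type $(0,0)$ is good. By Lemmas \ref{lem:base} and \ref{lem:glue}(i), so is every type $(\delta,f)$ with $\delta,f\geq0$. Starting from $(1,0)$ and $(1,1)$, Lemma \ref{lem:glue}(ii) with $\beta=(0,1)$ shows that every type $(1,f)$ is very good. The same lemma with $\beta=(1,0)$ then gives every type with $\delta\geq2$.
\end{proof}

\section{Degenerations of secant varieties}\label{sec:deg}

We return to arbitrary $s\geq2$ and $\rho\geq0$. Let $W\in\Omega_s$ be general and put $H=W+P_{N-1}$. The Wronski map is surjective, so $\Wr(W)$ has $g$ simple roots $c_1,\dots,c_g$, which are general points of $\C$. Let $C_0$ be the rational curve obtained from $\p^1$ by forming an ordinary cusp at each $c_i$. Set
\[ U=\{\Wr(W,v)\mid v\in H\}\cong H/W. \]
This is a space of dimension $r+1$, consisting of polynomials of degree at most $n_{s+1}=d$.

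The series $U\subset H^0(\p^1,\mathcal O(d))$ has no base points. At $\infty$, take $v=z^{N-s-1}$. At a finite point other than the $c_i$, take $v\in P_{N-1}$ vanishing to order exactly $s$. At $c_i$, where $W$ has orders $0,\dots,s-2,s$, take $v$ of order $s-1$. By \eqref{eq:wr} with $j=2$, the map defined by $U$ has zero derivative at each $c_i$. It therefore factors through $C_0$ and defines there a series $l_0$ of type $g^r_d$.

Let $\mathcal G$ be the moduli stack of pairs $(C,l)$, where $C$ is integral of genus $g$ with at worst ordinary cusps, and $G^r_d(C)$ is smooth of dimension $\rho$ at $l$. The relative variety of linear series has relative dimension at least $\rho$ everywhere. So $\mathcal G$ is smooth over the smooth stack of such curves, and pairs with $C$ smooth are dense in it. By \cite{FL,Gi,EH3}, $\mathcal G$ is irreducible.

\begin{lem}\label{lem:smooth}
The pair $(C_0,l_0)$ is a point of $\mathcal G$.
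\end{lem}

\begin{proof}
Since $l_0$ has no base points, a first-order deformation of $l_0$ is determined by its pullback to $\p^1$. This pullback is a tangent vector at $U$ to the locus in $G(r+1,P_{d+1})$ where the maps $v\mapsto(v(c_i),v'(c_i))$ all have rank at most one. By Lemma \ref{lem:petri}, applied with $(1,r+1)$ in place of $(s,m)$, these $g$ conditions are transverse. The tangent space of $G^r_d(C_0)$ at $l_0$ thus has dimension at most $(r+1)(d-r)-rg=\rho$.
\end{proof}

Put $V_0=\Sec(l_0)$. Let $V_0'\subset V_0$ be the open subscheme of reduced divisors that avoid $\infty$ and the cusps and impose exactly $k$ conditions.

\begin{prop}\label{prop:boundary}
We have $\dim V_0\leq\delta$ and $\dim(V_0\setminus V_0')<\delta$, a set of negative dimension being empty. The $S_e$-cover of $V_0'$ obtained by ordering the points is an open subscheme of $Y_W$. If $Y_W\neq\emptyset$, then $V_0'\neq\emptyset$.
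\end{prop}

\begin{proof}
Let $\widetilde V$ be the scheme of pairs $(Z,M)$, where $Z\subset C_0$ has length $e$, $W\subset M\subset H$, $\dim M=m$, and the $a$-dimensional space $M/W\subset U$ vanishes on $Z$. It surjects onto $V_0$. The map is an isomorphism where $Z$ imposes exactly $k$ conditions, and it has positive-dimensional fibres elsewhere.

If $\Wr(W)(p)\neq0$, the equations $\Wr(W,v)(p)=0$, for $v\in M$, generate the ideal of maximal minors of the jet map. So they are the equations of $\Sigma(p)$. This proves the assertion about the $S_e$-cover.

Suppose that the base scheme of $M/W$ on $C_0$ has length $\mu\geq1$ at a point $q$. We claim that
\begin{equation}\label{eq:weight}
\wt_q(M)\geq a\mu.
\end{equation}
At a smooth point, including $\infty$, this follows from \eqref{eq:wr} with $j=a$. At a cusp with local ring $\C[[t^2,t^3]]$, the ideals of colength $\mu$ are $(t^{\mu+1},t^{\mu+2})$ and, for $\mu\geq2$, the ideals $(t^\mu+\lambda t^{\mu+1})$. In either case $M/W$ has weight at least $a\mu+a-1$. Since $\Wr(W)$ has a simple zero at $q$, \eqref{eq:weight} again follows from \eqref{eq:wr}.

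Fix lengths $\mu_1,\dots,\mu_t\geq1$ with sum $e'\geq e$. Consider the tuples $(W,M,q_1,\dots,q_t)$ with $W\subset M\in\Omega_m$, with distinct $q_i\in\p^1$, and with $\wt_{q_i}(M)\geq a\mu_i$. By \eqref{eq:plucker} they form a family of dimension at most
\[ as+t+n-ae'=g+t+ak-ae'. \]
As $\dim\Omega_s=g$, the fibre over a general $W$ has dimension at most
\begin{equation}\label{eq:count}
t+ak-ae'=\delta-(a-1)(e'-e)-(e'-t).
\end{equation}

It remains to choose $Z$ inside the base scheme. Only a cusp with $\mu_i\geq3$ contributes parameters to this choice, and by the list of ideals above it contributes at most one. So the choice adds at most $(e'-t)/2$ to \eqref{eq:count}. Hence $\dim\widetilde V\leq\delta$, and equality requires $t=e'=e$.

In that case the count drops by one if some $q_i=\infty$. It also drops if $\Wr(W)(q_i)=0$. Indeed, either $\wt_{q_i}(M)>a$, or $M$ contains polynomials of orders $0,\dots,s-1$ at $q_i$, and then $\Wr(W)(q_i)=0$ is a non-trivial condition on $W\in G(s,M)$. Together with the description of the fibres of $\widetilde V\to V_0$, this proves both dimension bounds.

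If $Y_W\neq\emptyset$, its components have dimension at least $\delta$. By the last count, it contains a point with no $p_j$ at a cusp. So $V_0$ contains a divisor supported at smooth points, and hence has a component of dimension at least $\delta$. This component meets $V_0'$.
\end{proof}

\section{Irreducibility of secant varieties}\label{sec:proof}

\subsection{The cuspidal case}

We need a Bertini theorem for Grassmannians. It is in the spirit of \cite{De} and \cite{HM}, and we give a direct proof.

\begin{lem}\label{lem:bertini}
Let $\pi:Z\to G$ be a morphism from an irreducible variety to a Grassmannian. Suppose that $\pi$ is smooth along a curve $\Lambda\subset Z$ that maps isomorphically onto a line. Then the general fibre of $\pi$ is irreducible.
\end{lem}

\begin{proof}
Let $G'\to G$ be the normalisation of $G$ in the algebraic closure of $\C(G)$ in $\C(Z)$. We must show that it has degree one. The smooth locus of $\pi$ maps to $G'$. Since $\pi$ has local analytic sections there and $G'$ is normal, the image lies in the locus where $G'\to G$ is \'etale. Thus the line $\pi(\Lambda)$ lifts to this locus, and so do all nearby lines.

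Consider the pairs $(\lambda,x')$, where $x'\in G'$ and $\lambda$ is a line through the image of $x'$. They form an irreducible variety, because the lines through a point of $G$ are parametrised by a product of two projective spaces. The pairs for which $\lambda$ has a lift through $x'$ form a constructible subset containing a non-empty analytic open set. This subset is therefore dense. Hence the inverse image of a general line is a union of lifts of that line.

Suppose that $G'\to G$ has a branch divisor. A general line meets it transversally at general points. Over such a point some sheet has the local form $(t,y)\mapsto(t^i,y)$ with $i\geq2$, and no lift of the line passes through that sheet. This is a contradiction. By purity of the branch locus, $G'\to G$ is \'etale. It is trivial because $G$ is simply connected.
\end{proof}

\begin{prop}\label{prop:fibre}
Let $\delta\geq0$ and let $W\in\Omega_s$ be general. Then $Y_W$ is non-empty and generically smooth of pure dimension $\delta$. If $\delta>0$, it is irreducible.
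\end{prop}

\begin{proof}
By Proposition \ref{prop:X}, $Y$ is generically reduced of pure dimension $n+e-ae+as=g+\delta$. By Proposition \ref{prop:line}, it dominates $\Omega_s$. The first assertion follows from generic smoothness.

If $\delta>0$ and $H$ is general, then $Y_H$ is a Grassmann bundle over the irreducible variety $X_H$. Proposition \ref{prop:line} provides a curve in $Y_H$ that maps isomorphically onto a line in $G(s,H)$, and along which $Y_H\to G(s,H)$ is smooth. Now apply Lemma \ref{lem:bertini}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\mathcal V\to\mathcal G$ be the relative secant scheme. It is proper, and by Lemma \ref{lem:smooth} the scheme $V_0$ is one of its fibres. If $\delta<0$, then $V_0$ is empty by Proposition \ref{prop:boundary}, and so is the general fibre. This case is also contained in \cite{Fa}. Assume from now on that $\delta\geq0$.

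Let $\mathcal V^\circ\subset\mathcal V$ be the open subset where $\mathcal V\to\mathcal G$ is smooth of relative dimension $\delta$, and where the divisor is reduced, is supported at smooth points, and imposes exactly $k$ conditions. At such a divisor, smoothness of the fibre in dimension $\delta$ implies smoothness of the morphism, by the lower bound of Section \ref{sec:prelim}. Let $\widehat{\mathcal V}\to\mathcal V^\circ$ be the finite \'etale cover that orders the points. Propositions \ref{prop:boundary} and \ref{prop:fibre} show that
\[ V_0\cap\mathcal V^\circ\neq\emptyset,\qquad \dim(V_0\setminus\mathcal V^\circ)<\delta. \]
They also show that, for $\delta>0$, the fibre of $\widehat{\mathcal V}$ over $(C_0,l_0)$ is irreducible.

\smallskip
(i) Since $\mathcal V^\circ$ is non-empty and smooth over $\mathcal G$, the general fibre is non-empty. Choose a discrete valuation ring mapping to $\mathcal G$, with closed point over $(C_0,l_0)$ and generic point over the generic point of $\mathcal G$. After a finite extension, we may assume that the components of the generic fibres of $\mathcal V$ and $\widehat{\mathcal V}$ are geometrically irreducible.

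Every component of the generic fibre of $\mathcal V$ has dimension at least $\delta$. By properness, its closure meets the special fibre in dimension at least $\delta$. It therefore meets the special fibre of $\mathcal V^\circ$. So the generic fibre has pure dimension $\delta$ and is generically smooth. It is Cohen--Macaulay, hence reduced.

\smallskip
(ii) Over the valuation ring, $\widehat{\mathcal V}$ is smooth, so the closures of distinct components of its generic fibre are disjoint. Each closure meets the special fibre, by the previous paragraph and the finiteness of $\widehat{\mathcal V}\to\mathcal V^\circ$. The special fibre is irreducible, so there is only one component. Hence $\Sec(l)$ is irreducible. As $C^e\to C_e$ is finite and flat, the whole inverse image of $\Sec(l)$ in $C^e$ is irreducible too.

\smallskip
(iii) Let $\mathcal G^\circ\subset\mathcal G$ be the open set over which $\mathcal V$ is finite and \'etale. The construction $W\mapsto(C_0,l_0)$ maps a dense open subset of $\Omega_s$ to $\mathcal G^\circ$. By Proposition \ref{prop:boundary}, the pullback of $\mathcal V$ to this subset is the image of an open subset of $Y$. Unless $a=s=2$ and $\rho=0$, the variety $Y$ is irreducible by Proposition \ref{prop:X}. The pullback is then connected, so $\mathcal V$ is connected over $\mathcal G^\circ$, as required.

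In the remaining case $g=2k+4$ and $l=K_C-A$, where $A$ is one of the finitely many pencils of degree $k+3$. For $D\in\Sec(l)$, the series $l-D$ is again such a pencil. It differs from $A$, because $h^0(K_C-2A)=0$ by the Gieseker--Petri theorem. It determines $D$, because $\Sec(l)$ is finite. The monodromy group of these pencils is the full symmetric group \cite{EH3}. So the stabiliser of $A$ is transitive on the other pencils, and hence on $\Sec(l)$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
(i) A general $D$ lies in $\mathcal V^\circ$, so some $k$ of its points impose independent conditions. The inverse image of $\Sec(l)$ in $C^e$ is irreducible and $S_e$-invariant, so the same holds for any $k$ of the points.

(ii) Let $x$ be the ample class of $q+C_{e-1}\subset C_e$. The product of $x^\delta$ with the Porteous class of $\Sec(l)$ depends only on $g,r,d,e,f$ \cite[Chapter VIII, \S4]{ACGH}. It is positive by Theorem \ref{thm:main}(i). So the degeneracy locus is never empty.
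\end{proof}

\begin{rem}
The example in \cite[Remark 6.2]{Un}, proposed there as an empty secant variety of expected dimension zero, has $s=a=2$ and is covered by Theorem \ref{thm:main}. The argument given there excludes only those divisors for which $l-D$ is one prescribed pencil. In the first case of that example, the secant divisors are the eight nodes of a plane septic of genus $7$.
\end{rem}

\begin{thebibliography}{ACGH}
\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, \emph{Geometry of algebraic curves, Volume I}, Springer, 1985.
\bibitem[CL]{CL} A. Cela, C. Lian, \emph{Brill--Noether existence with secants}, arXiv:2609.26713.
\bibitem[CM]{CM} M. Coppens, G. Martens, \emph{Secant spaces and Clifford's theorem}, Compositio Math. 78 (1991).
\bibitem[Co]{Co} E. Cotterill, \emph{Geometry of curves with exceptional secant planes: linear series along the general curve}, Math. Z. 267 (2011).
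\bibitem[CHZ]{CHZ} E. Cotterill, X. He, N. Zhang, \emph{Secant planes of a general curve via degenerations}, arXiv:1901.06430.
\bibitem[De]{De} O. Debarre, \emph{Th\'eor\`emes de connexit\'e pour les produits d'espaces projectifs et les grassmanniennes}, Amer. J. Math. 118 (1996).
\bibitem[EH1]{EH1} D. Eisenbud, J. Harris, \emph{Divisors on general curves and cuspidal rational curves}, Invent. Math. 74 (1983).
\bibitem[EH2]{EH2} D. Eisenbud, J. Harris, \emph{A simpler proof of the Gieseker--Petri theorem on special divisors}, Invent. Math. 74 (1983).
\bibitem[EH3]{EH3} D. Eisenbud, J. Harris, \emph{Irreducibility and monodromy of some families of linear series}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).
\bibitem[Fa]{Fa} G. Farkas, \emph{Higher ramification and varieties of secant divisors on the generic curve}, J. London Math. Soc. 78 (2008).
\bibitem[FL]{FL} W. Fulton, R. Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. 146 (1981).
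\bibitem[Gi]{Gi} D. Gieseker, \emph{Stable curves and special divisors: Petri's conjecture}, Invent. Math. 66 (1982).
\bibitem[HM]{HM} H. Hironaka, H. Matsumura, \emph{Formal functions and formal embeddings}, J. Math. Soc. Japan 20 (1968).
\bibitem[LLV]{LLV} E. Larson, H. Larson, I. Vogt, \emph{Global Brill--Noether theory over the Hurwitz space}, Geom. Topol. 29 (2025).
\bibitem[La1]{La1} R. Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. 23 (1986).
\bibitem[La2]{La2} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem[So]{So} F. Sottile, \emph{The special Schubert calculus is real}, Electron. Res. Announc. Amer. Math. Soc. 5 (1999).
\bibitem[Sp]{Sp} D. Speyer, \emph{Schubert problems with respect to osculating flags of stable rational curves}, arXiv:1209.5409.
\bibitem[Un]{Un} M. Ungureanu, \emph{Geometry of intersections of some secant varieties to algebraic curves}, arXiv:1810.05461.
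\end{thebibliography}

\end{document}
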